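\documentclass[oneside,reqno]{amsart}
\usepackage{amssymb,amsmath,enumitem,geometry}

\newcommand{\ITM}{\mathrm{ITM}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\epsilon}
\newcommand{\Ren}{\mathcal{R}}
\newcommand{\vv}{\mathbf{v}}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{bk}{Boshernitzan--Kornfeld Conjecture}
\newtheorem*{main}{Main Theorem}
\newtheorem*{introT}{Transversality at All Scales}
\newtheorem*{introL}{Linear Dependence for Several Components}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Quantitative Transversality for Interval Translation Maps]
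{Quantitative Transversality for Interval Translation Maps
and the Boshernitzan--Kornfeld Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
An \emph{interval translation map} ($\ITM$) is a piecewise translation
$T\colon I\to I$ of an interval, not necessarily injective. It is of
\emph{finite type} if the images $T^n(I)$ stabilise.

We prove the conjecture of Boshernitzan and Kornfeld that, for every $r\ge2$,
almost every $\ITM$ on $r$ intervals is of finite type. Moreover, the closure
of the set of infinite type maps has less than full box dimension, and the
stabilisation time has a polynomial tail. The main tool is a transversality
theorem that holds at every scale and gives a perturbation lemma with uniform
constants. We also extend the linear dependence theorem of Drach, Staresinic
and van Strien to any number of components of the attractor, and answer their
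question about this case.
\end{abstract}

\maketitle

\section{Introduction}

Let $I:=[0,1)$ and $r\ge2$. An \emph{interval translation map} on $r$ intervals
is a map $T\colon I\to I$ of the form
\[
T(x)=x+\gamma_i\quad\text{for } x\in I_i:=[\beta_{i-1},\beta_i),
\qquad 0=\beta_0<\beta_1<\dots<\beta_r=1 .
\]
The admissible parameters $(\gamma,\beta)$ fill a convex polytope
$\ITM(r)\subset\R^{2r-1}$. The sets $X_n:=T^n(I)$ decrease to the
\emph{attractor} $X:=\bigcap_n X_n$. The map is of \emph{finite type} if
$X_{n+1}=X_n$ for some $n$, and of \emph{infinite type} otherwise.
Boshernitzan and Kornfeld \cite{BK95} found a map of infinite type, and the
following problem goes back to their paper.

\begin{bk}
For each $r\ge2$, Lebesgue almost every map in $\ITM(r)$ is of finite type.
\end{bk}

Infinite type was shown to have measure zero in special families by Bruin and
Troubetzkoy \cite{BT03} and Bruin \cite{Bru07}, and among double rotations in
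\cite{SIA05,BC12}. Volk \cite{Vol14} deduced the conjecture for $r=3$.
Artigiani, Fougeron, Hubert and Skripchenko \cite{AFHS21} proved that the
double rotations of infinite type have less than full Hausdorff dimension. Each
of these results rests on a renormalization designed for the family at hand;
see \cite{AAFHS26,HS26} for recent work on such families.

For general $r$, the strongest result we know of is due to Drach, Staresinic
and van Strien \cite{DSS26a,DSS26b,DSS26c}: the finite type maps contain an
open and dense set. It relies on their transversality theorem
\cite[Theorem 3.5]{DSS26a}, which determines the linear relations among the
itinerary vectors of one interval component of $X$, of periodic intervals, and
of critical connections outside $X$. The resulting perturbations have a size
that depends on the map in an uncontrolled way, so they give no estimate of
measure. We prove a quantitative form of transversality and deduce the
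conjecture, with a power saving.

\begin{main}
For every $r\ge2$ there are $C,\delta>0$ with the following property. For
$n\ge1$, let $\mathcal B_n$ be the set of maps in $\ITM(r)$ at distance less
than $1/n$ from a map with $X_{n+1}\ne X_n$. Then
\[
\operatorname{Leb}(\mathcal B_n)\le Cn^{-\delta}.
\]
In particular, the Boshernitzan--Kornfeld Conjecture holds, and the closure of
the set of infinite type maps has upper box dimension, hence also Hausdorff
dimension, at most $2r-1-\delta$.
\end{main}

The decay cannot be faster than $1/n$ (Remark \ref{rem:sharp}). We do not
determine the best exponent.

The proof uses a renormalization that is defined for any number of intervals.
Put $T$ in a suitable normal form and fix a scale $\tau>0$. On each side of
each discontinuity, take the adjacent interval of length $\tau$ and iterate it
until a discontinuity cuts it. The position of the cut is the scalar product of
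the parameter with an integer vector, the \emph{cut vector}. The full version
of the next statement is Theorem \ref{thm:trans} together with
Lemma \ref{lem:pert}.

\begin{introT}
Whenever all these intervals are eventually cut, the cut vectors form a basis
of the integer lattice, and the matrix with these rows has a non-negative
inverse. If the endpoints of the iterates stay $\eps\tau$ away from the
discontinuities, then all cuts can be moved independently, by up to
$\eps^2\tau/8$, without changing the itineraries.
\end{introT}

Nothing is assumed here about the attractor, and the size of the perturbation
does not depend on the lengths of the orbits.

We also strengthen \cite[Theorem 3.5]{DSS26a} in its original setting.
Question 3.6 of that paper asks whether it holds for several interval
components of $X$. The answer is as follows (Theorem \ref{thm:several} and
Example \ref{ex:several}).

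\begin{introL}
For $n+1$ interval components with disjoint orbits, a linear relation among the
itinerary vectors has the form found in \cite{DSS26a} if and only if $n$
explicit sums of its coefficients vanish. These conditions cannot be dropped,
even for two components.
\end{introL}

Several of our ideas have precedents. Inducing near all discontinuities at once
is the principle of the Ferenczi--Zamboni induction for interval exchanges
\cite{FZ10}, and our normal form is a non-invertible relative of the bipartite
exchanges of Delecroix and Ulcigrai \cite{DU15}. Proposition \ref{prop:nondiv}
is in the spirit of the estimates of Boshernitzan \cite{Bos85} and Minsky and
Weiss \cite{MW14}. The plan of combining recurrence of a renormalization with
an open set of trapped parameters is that of Nogueira's theorem on exchanges
with flips \cite{Nog89}. Extremal gaps between marked orbits are used in
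\cite{DSS26a}, and density is obtained by perturbing eventually periodic maps
in \cite{DSS26c}. The proof of the Main Theorem does not use results from these
papers.

Section \ref{sec:prelim} introduces the normal form and the renormalization.
Section \ref{sec:trans} contains the two transversality theorems. The Main
Theorem is proved in Section \ref{sec:proof}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and conventions}

Let $S$ be a finite set, $E:=S\times\{+,-\}$ and $d:=|E|$. For $e=(j,\pm)$ put
$o(e):=j$ and $\sigma_e:=\pm1$. The phase space is $S\times\R$. We call
$\{j\}\times\R$ the \emph{line} $j$ and $(j,0)$ its \emph{origin}, and we
identify a point with its real coordinate when the line is understood. The
\emph{half-lines} are
\[
H_{(j,+)}:=\{j\}\times[0,\infty),\qquad H_{(j,-)}:=\{j\}\times(-\infty,0).
\]
Intervals in phase space have the form $[a,b)$. An interval is \emph{cut} if it
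has an origin in its interior; otherwise it lies in one half-line. As in
\cite{DSS26a}, the \emph{signed points} $x^+$ and $x^-$ lie immediately to the
right and left of $x$, and are iterated by taking one-sided limits.

A \emph{type} is any map $t\colon E\to S$. A type and a vector $\theta\in\R^E$
define a map $F$ of $S\times\R$ by
\[
F(x):=(t(e),\,x+\theta_e)\qquad\text{for } x\in H_e .
\]
We say that $F$ is in \emph{normal form}, and write $F=F_{t,\ell}$, if
\[
\theta_e=-\sigma_e\ell_e\quad\text{with}\quad \ell\in\Lambda:=(0,\infty)^E .
\]
Then $S\times[-L,L]$ is forward invariant for $L\ge|\ell|$, where $|\ell|$ is
the maximum norm.

A \emph{word} is a non-empty sequence $w=e_0\dots e_{m-1}$ with
$t(e_i)=o(e_{i+1})$. It has length $|w|=m$, it \emph{ends} on the line
$t(e_{m-1})$, and it is \emph{closed} if this line is $o(e_0)$. Put
$\theta_w:=\sum_i\theta_{e_i}$. A set $K$ \emph{follows} $w$ if
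$F^i(K)\subset H_{e_i}$ for $0\le i<m$; then $F^m$ acts on $K$ as the
translation by $\theta_w$. A vector is \emph{generic} if its coordinates are
rationally independent. If $\ell$ is generic, then $\theta_w\neq0$ for every
word $w$.

The letter $C$ denotes positive constants that depend only on $d$. For a set
$Z$, we write $|Z|$ for its Lebesgue measure.

\subsection{Basic results and definitions}

\begin{lemma}[Normal form]\label{lem:normal}
Let $S=\Z/r\Z$. For $T\in\ITM(r)$ and $1\le j\le r$, put
\[
t(j-1,+):=j,\quad \ell_{(j-1,+)}:=\beta_j-\beta_{j-1},\qquad
t(j,-):=0,\quad \ell_{(j,-)}:=\beta_j+\gamma_j .
\]
Then $\ell=\ell(T)$ lies in $(0,1]^E$, and $T$ is the first return map of
$F_{t,\ell}$ to $\{0\}\times I$.
\end{lemma}

\begin{proof}
Since $T(I_j)\subset I$, we have
$0<\beta_j-\beta_{j-1}\le\beta_j+\gamma_j\le1$. For $x\in I_j$, the orbit of
$(0,x)$ continues with
$(1,x-\beta_1),\dots,(j,x-\beta_j),(0,x+\gamma_j)$, and $x-\beta_j<0$.
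\end{proof}

Here $d=2r$, and $T\mapsto\ell(T)$ is an affine embedding of $\ITM(r)$ into the
hyperplane $\sum_j\ell_{(j,+)}=1$, which has the same dimension.

\begin{definition}[Renormalization]
Let $F=F_{t,\ell}$ and $\tau>0$. Put $W_\tau:=S\times[-\tau,\tau)$ and
$D_e=D_e(\tau):=H_e\cap W_\tau$. Let $n_e\ge1$ be the first time at which
$F^{n_e}(D_e)$ is cut, and suppose that all $n_e$ are finite. Then $D_e$
follows a word $w_e$ of length $n_e$, its \emph{cut word}. Let $t'(e)$ be the
line on which $w_e$ ends, and let
$\ell'_e:=-\sigma_e\theta_{w_e}\in(0,\tau)$. We set
\[
\Ren_\tau(t,\ell):=(t',\ell').
\]
\end{definition}

The map $F':=F_{t',\ell'}$ is again in normal form. It sends $W_\tau$ into
itself and agrees with $F^{n_e}$ on $D_e$.

\begin{definition}
Let $0<\eps<1$. The pair $(t,\ell)$ is \emph{$(\eps,\tau)$-regular} if
$\Ren_\tau(t,\ell)$ is defined and, for all $e$ and $1\le m\le n_e$, both
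endpoints of $F^m(D_e)$ are at distance at least $\eps\tau$ from the origin of
their line. In particular, $\ell'_e\ge\eps\tau$.

A type $t$ is \emph{terminal} if $t(j,+)=t(j,-)=j$ for every $j\in t(E)$.
\end{definition}

Cut words and regularity are unchanged if $\ell$ and $\tau$ are multiplied by
the same positive number.

\begin{lemma}\label{lem:basic}
\leavevmode
\begin{enumerate}[label=(\alph*)]
\item If $\ell$ is generic, then $\Ren_\tau(t,\ell)$ is defined for every
$\tau>0$.
\item Let $\Ren_\tau(t,\ell)=(t',\ell')$ and $\tau'\le\tau$. Then
$\Ren_{\tau'}(t,\ell)=\Ren_{\tau'}(t',\ell')$ whenever either side is defined.
If $(t,\ell)$ is $(\eps,\tau)$-regular, $(t',\ell')$ is
$(\eps',\tau')$-regular and $\eps'\tau'\le\eps\tau$, then $(t,\ell)$ is
$(\eps',\tau')$-regular.
\item Renormalization does not change a terminal type.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) If $D_e$ is never cut, its iterates are intervals of length $\tau$ in a
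bounded set, so two of them meet. These two have the same infinite itinerary,
which is therefore $www\dots$ for a closed word $w$. Since $\theta_w\ne0$, the
orbit is unbounded, a contradiction.

(b) Let $K$ be an $F'$-iterate of $D_e(\tau')$ that has not yet been cut. It
lies in some $D_f(\tau)$, so $F'(K)=F^{n_f}(K)$. For $0<m<n_f$, the interval
$F^m(K)$ lies in $F^m(D_f(\tau))$. Hence it is not cut, and in the regular case
it is at distance at least $\eps\tau$ from the origin. Both claims follow.

(c) If $t$ is terminal, all iterates $F^m(D_e)$ with $m\ge1$ lie on the line
$t(e)$.
\end{proof}

\section{Transversality of Dynamical Vectors}\label{sec:trans}

\subsection{Cut vectors}

Suppose that $\Ren_\tau(t,\ell)=(t',\ell')$ is defined, and let
$(\mathbf 1_e)_{e\in E}$ be the standard basis of $\Z^E$. If a point $p$ first
reaches an origin after following $e_0\dots e_{m-1}$, put
\[
\vv(p):=\sum_{i<m}\sigma_{e_i}\mathbf 1_{e_i},
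\qquad\text{so that}\qquad p=\langle \vv(p),\ell\rangle .
\]
For an origin $p$, put $\vv(p):=0$. The point $a_e:=\sigma_e\ell'_e$ is
interior to $D_e$ and first reaches an origin at time $n_e$. The
\emph{cut vectors} are $\vv_e:=\sigma_e\vv(a_e)$. Let $A$ be the matrix with
rows $\vv_e$, so that $\ell'=A\ell$.

Let $\mathcal M$ be the set of combinations of the cut vectors with
non-negative integer coefficients. Let $\mathcal P$ consist of the origins and
the points $F^m(a_e)$ with $e\in E$ and $0\le m<n_e$.

\begin{theorem}[Transversality at all scales]\label{thm:trans}
Whenever $\Ren_\tau(t,\ell)$ is defined, the following hold.
\begin{enumerate}
\item If $p<p'$ are points of $\mathcal P$ on the same line, then
$\vv(p')-\vv(p)\in\mathcal M$.
\item Every $\mathbf 1_e$ lies in $\mathcal M$. Thus
$A\in\mathrm{GL}_d(\Z)$, and $A^{-1}$ has non-negative entries.
\end{enumerate}
\end{theorem}

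\begin{proof}
We first show that no point of $\mathcal P$ lies strictly between $a_e$ and the
origin of its line. Suppose that $p=F^m(a_f)$ does, with $m<n_f$. No interior
point of $D_e$ reaches an origin before time $n_e$, and only $a_e$ does so at
that time. Since $p$ reaches an origin at time $n_f-m$, we get $m+n_e<n_f$. On
the other hand, $F^m(D_f)$ lies in $H_e$, has length $\tau$, and has $p$ in its
interior. As $|p|<|a_e|<\tau$, it also has $a_e$ in its interior. Hence
$F^{m+n_e}(D_f)$ is cut, contrary to the definition of $n_f$.

A \emph{gap} is a pair of consecutive points of $\mathcal P$ on a line. It
suffices to prove (1) for gaps. Suppose that it fails, and let $(p,p')$ be a
shortest gap for which it fails. By the first paragraph, a gap with an origin
as an endpoint has difference vector $\vv_e$ for some $e$. So neither $p$ nor
$p'$ is an origin, and they lie in the same half-line. Their images belong to
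$\mathcal P$, and
\[
\vv(Fp')-\vv(Fp)=\vv(p')-\vv(p)\notin\mathcal M .
\]
Thus (1) fails for one of the gaps between $Fp$ and $Fp'$. By minimality, this
gap is $(Fp,Fp')$ itself. We can repeat the argument indefinitely, which is
impossible because $p$ reaches an origin. This proves (1).

If $\ell_e<\tau$, then $n_e=1$ and $\ell'_e=\ell_e$. Otherwise
$\ell'_e<\tau\le\ell_e$. In both cases
$-\sigma_eF(a_e)=\ell_e-\ell'_e\ge0$. Applying (1) to $F(a_e)$ and the origin
of its line gives $-\sigma_e\vv(Fa_e)\in\mathcal M$. Therefore
$\mathbf 1_e=\vv_e-\sigma_e\vv(Fa_e)\in\mathcal M$.
\end{proof}

\subsection{Two consequences of Theorem \ref{thm:trans}}

\begin{lemma}[Uniform perturbation lemma]\label{lem:pert}
Let $(t,\ell)$ be $(\eps,\tau)$-regular, let
$|\tilde\ell'-\ell'|\le\eps^2\tau/8$, and put
$\tilde\ell:=A^{-1}\tilde\ell'$. Then $|\tilde\ell_e-\ell_e|\le\ell_e/8$ for
all $e$. The pair $(t,\tilde\ell)$ is $(\eps/2,\tau)$-regular and has the same
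cut words as $(t,\ell)$. In particular,
$\Ren_\tau(t,\tilde\ell)=(t',\tilde\ell')$.
\end{lemma}

\begin{proof}
Since $\ell'_e\ge\eps\tau$, the inequality
\[
|\langle \vv,\tilde\ell-\ell\rangle|\le\tfrac{\eps}{8}\langle \vv,\ell\rangle
\]
holds for the cut vectors, and hence for all $\vv\in\mathcal M$. Taking
$\vv=\mathbf 1_e$ gives the first claim.

Let $1\le m\le n_e$ and $p=F^m(a_e)$. An endpoint of $F^m(D_e)$ has the form
$z=z_0+\langle \vv(p)-\vv(a_e),\ell\rangle$, where $z_0$ is an endpoint of
$D_e$. Let $\tilde z$ be the same expression with $\tilde\ell$ in place of
$\ell$. Both $\vv(p)$ and $\vv(a_e)$ lie in $\pm\mathcal M$, and
$|z|\ge\eps\tau$. Hence
\[
|\tilde z-z|\le\tfrac\eps8\,(|p|+|a_e|)\le\tfrac\eps8\,(|z|+2\tau)\le|z|/2 .
\]
So $\tilde z$ has the sign of $z$, and $|\tilde z|\ge\eps\tau/2$. By induction
on $m$, the numbers $\tilde z$ are the endpoints of
$F_{t,\tilde\ell}^m(D_e)$. The remaining claims follow.
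\end{proof}

Suppose that $(t,\ell)$ is $(\eps,\tau)$-regular and $|\ell|\le2$. Since
$\ell=A^{-1}\ell'$ and $A^{-1}\ge0$, the entries of $A^{-1}$ are at most
$2/(\eps\tau)$. Cramer's rule gives
\begin{equation}\label{eq:norm}
\max_e n_e=\|A\|\le C(\eps\tau)^{1-d},
\end{equation}
where $\|A\|$ is the operator norm for the maximum norm.

\begin{lemma}[Stabilisation]\label{lem:stab}
Let $T\in\ITM(r)$ and $\ell=c\,\ell(T)$, with $c\in[1,2]$ and $t$ as in
Lemma \ref{lem:normal}. Suppose that $(t,\ell)$ is $(\eps,\tau)$-regular for
some $\tau\le1$, and that $t'$ is terminal. Then $X_{n+1}=X_n$ for all
$n\ge C(\eps\tau)^{-d}$.
\end{lemma}

\begin{proof}
Let $x\in H_e\setminus W_\tau$. Iterate $x$ and $a_e$ together until the closed
segment between them contains an origin. This happens at some time $m\le n_e$,
and then
\[
|F^m(x)|\le|x-a_e|=|x|-\ell'_e\le|x|-\eps\tau .
\]
By \eqref{eq:norm}, every point of $S\times[-2,2]$ therefore enters $W_\tau$
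within $C(\eps\tau)^{-d}$ steps.

One step of $F'$ then takes it to a line $j\in t'(E)$, which is $F'$-invariant.
After at most $1+1/\eps$ further steps of $F'$, it lies in
\[
R_j:=\{j\}\times[-\ell'_{(j,+)},\,\ell'_{(j,-)}).
\]
The map $F'$ exchanges two subintervals of $R_j$, so $F'(R_j)=R_j$. Hence the
forward $F$-orbit $Y$ of $\bigcup_{j\in t'(E)}R_j$ is a finite union of
intervals with $F(Y)=Y$. Comparing lengths shows that $F$ is injective on $Y$.

Rescale $T$ by $c$, so that it is the first return map of $F$ to
$\{0\}\times[0,c)$. We have shown that $X_n\subset Y$ for
$n\ge C(\eps\tau)^{-d}$. Then $T$ is injective on $X_n$, so
$|X_{n+1}|=|X_n|$. These sets are nested finite unions of half-open intervals,
so they are equal.
\end{proof}

\subsection{Several components of the attractor}

This subsection is not needed for the Main Theorem. Let $T\in\ITM(r)$, and let
$X^\circ$ be the union of the \emph{interval components} of $X$, that is, of
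the components that are non-trivial intervals. By
\cite[Lemmas 2.6 and 2.8]{DSS26a}, $T$ is a bijection of $X^\circ$, and the
first return map to an interval component $J$ is a bijection of $J$. Moreover,
the points that land on a discontinuity before returning divide $J$ into
finitely many \emph{continuity intervals}, each of which returns as a whole. A
maximal interval of periodic points with a common itinerary has the same
properties, with a single continuity interval.

Let $J_0,\dots,J_n$ be intervals of these two kinds, with pairwise disjoint
orbits. As in the statement of \cite[Theorem 3.5]{DSS26a}, assume that their
signed endpoints land on discontinuities before returning. The iterates of a
continuity interval $[a,a')$ before its return are the \emph{floors} of a
\emph{tower}. The \emph{sides} of the tower are the orbits of $a^+$ and $a'^-$
up to the return.

Split each side into pieces at the visits to discontinuities that precede the
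return. To a piece from $x$ to $T^m(x)$ we attach the vector
\[
\sum_{k=1}^r\#\{0\le i<m: T^i(x)\in I_k\}\,\mathbf e_k
+\mathbf f(x)-\mathbf f(T^mx)\ \in\ \R^r\oplus\R^{r-1},
\]
where $\mathbf e_k,\mathbf f_k$ are the standard basis vectors and
$\mathbf f(\beta_k^\pm):=\mathbf f_k$. For the first piece, which may have
$m=0$, the term $\mathbf f(x)$ is omitted; this gives a \emph{landing vector}.
For the last piece, the term $\mathbf f(T^mx)$ is omitted; this gives a
\emph{return vector}.

Let $\mathcal V_i$ be the family of vectors obtained from $J_i$, where the
common landing vector of $a^+$ and $a^-$ is listed once. Let $\mathcal V_*$ be
the family of vectors of the pieces that lead from a signed discontinuity
outside $X$ to the next discontinuity on its orbit. The vectors along the two
sides of a tower have the same sum. We call this a \emph{tower relation}.

\begin{theorem}\label{thm:several}
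Suppose that $\sum\alpha(\vv)\vv=0$, the sum being over
$\mathcal V_0\sqcup\dots\sqcup\mathcal V_n\sqcup\mathcal V_*$. Let $m_i$ be the
sum of the coefficients of the return vectors in $\mathcal V_i$, minus the sum
of the coefficients of the landing vectors in $\mathcal V_i$. Then
$m_0+\dots+m_n=0$. The relation is a linear combination of tower relations if
and only if $m_1=\dots=m_n=0$.
\end{theorem}

In \cite[Theorem 3.5]{DSS26a}, the intervals $J_1,\dots,J_n$ are periodic, and
the landing and return vectors on each of their sides appear only through their
sum. Then $m_1=\dots=m_n=0$ automatically, so that theorem is a special case.

\begin{proof}
Adding all $\mathbf f$-coordinates gives $\sum m_i=0$. Tower relations have all
$m_i=0$. Conversely, assume that all $m_i$ vanish. Define a signed measure and
a step function by
\[
\nu:=\sum_{\vv}\alpha(\vv)\sum_{0\le i<m}\delta_{T^i(x)},
\qquad \varphi(y):=\nu\{p:p<y\},
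\]
where $x$ and $m$ refer to the piece of $\vv$. Identities between step
functions are understood up to finitely many points.

The $\mathbf e$-coordinates of the relation say that $\nu(I_k)=0$ for all $k$.
Hence $\nu\{p\in I_k:T(p)<y\}$ equals $\varphi(y-\gamma_k)$ if $y\in T(I_k)$,
and equals $0$ otherwise. Summing over $k$ gives
\begin{equation}\label{eq:transfer}
\sum_{x\in T^{-1}(y)}\varphi(x)-\varphi(y)=g(y):=(T_*\nu-\nu)\{p:p<y\}.
\end{equation}
The measure $T_*\nu-\nu$ telescopes to
$\sum\alpha(\vv)(\delta_{T^m(x)}-\delta_x)$. Forget the signs of the points. By
the $\mathbf f$-coordinates of the relation, everything then cancels except the
ends of the return pieces and the starts of the landing pieces. Those belonging
to $\mathcal V_i$ lie in $\overline{J_i}$ and have total mass $m_i=0$, so their
contribution $g_i$ to $g$ vanishes outside $J_i$.

By \eqref{eq:transfer} and induction, $\varphi$ vanishes outside every $X_k$.
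Being a step function, it vanishes outside $X^\circ$. Since $T$ is a bijection
of $X^\circ$, \eqref{eq:transfer} becomes
\begin{equation}\label{eq:inv}
\varphi(x)-\varphi(Tx)=g(Tx)\qquad\text{for } x\in X^\circ .
\end{equation}

If $\vv$ is not a landing vector, its piece starts at a signed discontinuity
$\beta^\pm$, and no other piece puts mass there. As $\nu(I_k)=0$ for all $k$,
we get
\begin{equation}\label{eq:coef}
\alpha(\vv)=\pm\lim_{h\downarrow0}\varphi(\beta\pm h).
\end{equation}
Thus $\alpha=0$ on $\mathcal V_*$. Consequently $\nu$ has no atoms in the
interior of a floor, and \eqref{eq:inv} shows that $\varphi$ is constant on
each tower.

For a tower relation, $\varphi$ is the indicator function of the tower. After
subtracting tower relations, we may therefore assume that $\varphi=0$ on all
towers. By \eqref{eq:coef}, only landing vectors can now have non-zero
coefficients. Up to sign, these coefficients are the jumps of the functions
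$g_i$, and $g_i=0$ by \eqref{eq:inv}.
\end{proof}

\begin{example}\label{ex:several}
Let $r=7$ and $\beta_k=k/7$. Let $T$ exchange $I_2$ with $I_3$, exchange $I_5$
with $I_6$, and map each of $I_1,I_4,I_7$ onto $I_3$. Then $X$ has two
invariant components, $[\beta_1,\beta_3)$ and $[\beta_4,\beta_6)$, with landing
vectors $-\mathbf f_1,\dots,-\mathbf f_6$. The connections
$\beta_3^+\mapsto\beta_2^+$ and $\beta_4^-\mapsto\beta_3^-$ give the vectors
$\mathbf e_4+\mathbf f_3-\mathbf f_2$ and
$\mathbf e_4+\mathbf f_4-\mathbf f_3$ in $\mathcal V_*$. Their difference is a
combination of landing vectors. This relation has non-zero coefficients on
$\mathcal V_*$, so \cite[Question 3.6]{DSS26a}, as posed, has a negative
answer.
\end{example}

\section{Proof of the Main Theorem}\label{sec:proof}

\subsection{Overview of the proof}

Fix a type $t$. Let $N_\tau$ be the set of generic $\ell\in\Lambda$ for which
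the type of $\Ren_\tau(t,\ell)$ is not terminal. By Lemma \ref{lem:basic},
$N_{\tau'}\subset N_\tau$ for $\tau'\le\tau$. Let $\mu$ be the probability
measure on $\Lambda$ with density proportional to $(1+|\ell|)^{-d-1}$. The Main
Theorem will follow from the next estimate.

\begin{theorem}\label{thm:decay}
There is $\delta_0=\delta_0(d)\in(0,\frac1{40}]$ such that
$\mu(N_\tau)\le C\tau^{\delta_0}$ for all $\tau>0$.
\end{theorem}

In Subsection \ref{sub:nondiv} we show that, at any given scale, most
parameters are regular. By Lemma \ref{lem:pert}, a regular parameter lies in a
region that $\Ren_\tau$ maps linearly onto a cube of side comparable to $\tau$.
After rescaling, only finitely many cubes and types are needed. In
Subsection \ref{sub:dense} we show that each such cube contains an open set of
parameters that become terminal. So a fixed proportion of the regular part of
$N_\tau$ is lost whenever the scale drops by a fixed factor. In
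Subsection \ref{sub:decay} we turn this into a power law.

\subsection{Most parameters are regular}\label{sub:nondiv}

\begin{proposition}\label{prop:nondiv}
Let $t$ be any type, and let $Q\subset[0,\infty)^E$ be an axis-parallel cube of
side at least $\tau$. The set of $\ell\in Q\cap\Lambda$ for which $(t,\ell)$ is
not $(\eps,\tau)$-regular has measure at most $C\sqrt\eps\,|Q|$.
\end{proposition}

We rescale so that $\tau=1$, and work along lines. Fix any $\theta\in\R^E$ and
a bounded interval $U\subset\R$ with $|U|\ge1$. Let $F_u$ be the map with
translations $\theta_e+u$; it need not be in normal form. Under $F_u$, a word
$w$ has translation $\theta_w(u)=\theta_w+|w|u$. Induction on the number of
steps gives the following observation.
\begin{itemize}
\item[$(*)$] Suppose that an interval $K$ follows $w$ under $F_u$, and that
$|u'-u|\le h/|w|$. Then every point of $K$ at distance more than $h$ from the
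endpoints of $K$ follows $w$ under $F_{u'}$.
\end{itemize}

We first deal with intervals that are almost periodic.

\begin{lemma}\label{lem:cycles}
Let $0<\rho\le\frac1{16}$. Let $Z_\rho$ be the set of $u\in U$ such that some
interval $K\subset S\times[-2,2]$ of length $\frac12$ follows, under $F_u$, a
closed word $v$ with $|\theta_v(u)|\le\rho$. Then $|Z_\rho|\le C\rho|U|$.
\end{lemma}

\begin{proof}
For $u\in Z_\rho$, choose $K$ and then a shortest such word $v$. We claim that
$|\theta_x(u)|>\frac14$ for every closed proper prefix $x$ of $v$.

Suppose not, and write $v=xy$. Then $y$ is closed and
$|\theta_y(u)|\le\frac14+\rho<\frac12$. The interval $K+\theta_x(u)$ follows
$y$ and meets $K$, so $y$ is a prefix of $v$, say $v=yx'$. Likewise,
$K+\theta_y(u)$ follows $x'$ and meets $K$, so $x'$ is a prefix of $v$, and
$x'=x$. Thus $xy=yx$. Commuting words are powers of a common word
\cite[Section 1.3]{Lot83}, so $v=v_0^k$ with $k\ge2$. Then $v_0$ is closed, $K$
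follows $v_0$, and $|\theta_{v_0}(u)|\le\rho$. This contradicts the choice of
$v$ and proves the claim.

Choose $g\in S\times(\frac18\Z\cap[-2,2])$ within $\frac1{16}$ of the centre of
$K$. Let $|u'-u|\le1/(16|v|)$. By $(*)$, the point $g$ follows $v$ under
$F_{u'}$. Moreover, $|\theta_v(u')|\le\frac18$, while
$|\theta_x(u')|>\frac18$ for every closed proper prefix $x$. So $v$ is
determined by $g$ and $u'$: it is the itinerary of $g$ up to its first return
to within $\frac18$ of itself.

Fix $g$. For each word $v$ that arises together with $g$, pick one parameter
$u_v\in Z_\rho$ at which it does. By the previous paragraph, the intervals of
radius $1/(16|v|)$ about the points $u_v$ are pairwise disjoint. Hence
$\sum_v1/|v|\le8|U|+1\le9|U|$. The set $\{u:|\theta_v(u)|\le\rho\}$ has length
$2\rho/|v|$. Summing over $v$ and over the finitely many $g$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:nondiv}]
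We may assume that $\rho:=\sqrt\eps\le\frac1{64}$. Fix $e\in E$, an endpoint
$z$ of $D_e=D_e(1)$, and a line $j$. Let $\mathcal W$ be the set of words $w$
ending on $j$ for which there is $u_w\in U$ such that $D_e$ follows $w$ under
$F_{u_w}$ and $|z+\theta_w(u_w)|<\eps$. Fix one such $u_w$ for each $w$, and
put
\[
B_w:=\{u\in U:|z+\theta_w(u)|<\eps\},\qquad
P_w:=\{u\in\R:|u-u_w|\le\rho/|w|\}.
\]
Then $B_w\subset P_w$ and $|B_w|\le2\eps/|w|=\rho|P_w|$.

Suppose that $P_w$ meets $P_{w'}$ for some $w'\in\mathcal W$ with $w'\neq w$
and $|w'|\le|w|$. Let $u\in B_w$. Then $|u-u_{w'}|\le3\rho/|w'|$. By $(*)$, the
middle half of $D_e$ follows both $w$ and $w'$ under $F_u$. Hence $w=w'v$, and
$v$ is closed because $w$ and $w'$ end on the same line. Furthermore,
\[
|z+\theta_{w'}(u)|\le\eps+3\rho,\qquad |\theta_v(u)|\le2\eps+3\rho\le4\rho .
\]
The image of the middle half of $D_e$ under $F_u^{|w'|}$ lies in
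$S\times[-2,2]$ and follows $v$. Therefore $B_w\subset Z_{4\rho}$.

For the remaining words $w\in\mathcal W$, the intervals $P_w$ are pairwise
disjoint, so their lengths add up to at most $2|U|$. Thus
\[
\Bigl|\bigcup_{w\in\mathcal W}B_w\Bigr|\le|Z_{4\rho}|+2\rho|U|
\le C\sqrt\eps\,|U| .
\]

Now let $h\ge1$ be the side of $Q$. The families $F_u$ are the lines in
$\ell$-space with direction $(-\sigma_e)_{e\in E}$. On each line, the part
inside $Q$ is contained in a $u$-interval $U$ of length $h$. By
Lemma \ref{lem:basic}(a), a generic parameter in this part that is not
$(\eps,1)$-regular belongs to one of the sets $B_w$, for some choice of $e$,
$z$ and $j$. The lines enter $Q$ through $d$ faces, each of area $h^{d-1}$. The
proposition follows from Fubini's theorem.
\end{proof}

\subsection{Terminal types are dense}\label{sub:dense}

\begin{proposition}\label{prop:dense}
Let $t$ be any type, and let $U\subset\Lambda$ be open and non-empty. There are
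$\tau>0$ and a non-empty open set $U'\subset U$ such that
$\Ren_\tau(t,\ell)$ is defined and has terminal type for all $\ell\in U'$.
\end{proposition}

\begin{proof}
In this proof we allow the discontinuity on the line $j$ to be at a point
$b_j$, and shift the half-lines accordingly. The map with data $(\theta,b)$ is
conjugate, by translating the lines, to the map with discontinuities at the
origins and translations $\theta_e+b_{o(e)}-b_{t(e)}$.

\smallskip
\emph{Step 1: an eventually periodic map.} Choose an integer $q\ge1$, a vector
$\theta^0\in q^{-1}\Z^E$, and points $b^0_j$ that are pairwise distinct modulo
$q^{-1}\Z$, so that the resulting map $F_0$ is conjugate to a map with
parameter in $U$. Every orbit of $F_0$, signed or not, is bounded and stays in
one residue class. So it is eventually periodic, and it meets at most one of
the discontinuities.

Let $v$ be the itinerary of a periodic point over its minimal period. Since
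$\theta^0_v=0$, the word $v$ contains letters of both signs and is not a proper
power. The points that follow $v$ form a bounded interval of periodic points.
We call its $|v|$ iterates the \emph{floors} of a \emph{band} $B$. The right
ends of the floors form a periodic orbit of points $x^-$. By maximality of the
interval, this orbit meets a discontinuity. It meets only one, say on the line
$j(B)$, and does so once per period. The same holds for the left ends. The band
is determined by $j(B)$, so there are finitely many bands.

For $e=(j,\pm)$, let $B(e)$ be the band in which the orbit of $(b^0_j)^\pm$
ends. Either this signed point is periodic, or its orbit never meets a
discontinuity again and ends in the interiors of the floors of $B(e)$.

\smallskip
\emph{Step 2: distinct bands have distinct letter counts.} Let $O$ and $O'$ be
periodic orbits with equally many points in each half-line. Let
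$\pi\colon O\to O'$ be the bijection that is increasing on each line. It
preserves half-lines. Hence $F_0\circ\pi\circ(F_0|_O)^{-1}$ is also a
line-preserving bijection $O\to O'$, with the same sum of squared displacements
as $\pi$. By the rearrangement inequality, $\pi$ is the only line-preserving
bijection that minimises this sum. So $\pi$ commutes with $F_0$. The two orbits
then have the same itinerary, and lie in the same band.

\smallskip
\emph{Step 3: making the bands drift.} Let $\theta$ be generic and close to
$\theta^0$, with $\theta_e>\theta^0_e$ for all $e$. For a band $B$ with word
$v$, put $\alpha_B:=\theta_v$. These numbers are positive, and by Step 2 they
are pairwise distinct. The \emph{exit} of $B$ is
\[
G_B:=\{j(B)\}\times[b_{j(B)},\,b_{j(B)}+\alpha_B).
\]
There is $\eta>0$ such that, whenever $|\theta-\theta^0|$, $|b-b^0|$ and all
$\alpha_B$ are less than $\eta$, the map $F$ with data $(\theta,b)$ has its
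normal form in $U$ and satisfies the following.
\begin{itemize}
\item[$(**)$] Let $e=(j,\pm)$ and $B=B(e)$. A point of $H_e$ within $\eta$ of
$b_j$, signed or not, follows the $F_0$-itinerary of $(b_j^0)^\pm$ until it
arrives in $G_B$. On the way it can come close only to the discontinuity
$b_{j(B)}$, once per period of $B$, and, if $(b_j^0)^\pm$ is a periodic point
of sign $+$, to $b_j$, from which it recedes.
\end{itemize}
Indeed, the point shadows the $F_0$-orbit for the fixed number of steps needed
to reach $B$. From then on it moves to the right relative to the floors, by
$\alpha_B$ per period. Every floor is at a fixed positive distance from the
discontinuity on its line, except that one floor touches it with its left end
and one with its right end. The first contact is harmless: either the point
started to the right of that discontinuity, or it entered $B$ at a distance
from the left ends that is bounded below independently of $\eta$. At the second
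contact the point eventually crosses $b_{j(B)}$, and overshoots by less than
$\alpha_B$. This proves $(**)$.

Fix $\theta$ as above, and put $\phi(B):=B((j(B),+))$. By $(**)$, the points of
$G_B$ are carried into $G_{\phi(B)}$, in bounded time, by a map of the form
\[
x\longmapsto x+c_B \pmod{\alpha_{\phi(B)}},
\]
where $c_B$ does not depend on $b$.

\smallskip
\emph{Step 4: placing the discontinuities.} Let $B_0,\dots,B_{m-1}$ be a cycle
of $\phi$, labelled so that $\alpha_{B_0}$ is the smallest of its drifts. Fix
$b_{j(B_0)}$ and put $K_0:=G_{B_0}$. For $i=1,\dots,m-1$ in turn, choose
\[
b_{j(B_i)}\notin\overline{K_{i-1}}+c_{B_{i-1}}+\alpha_{B_i}\Z .
\]
Since $|K_{i-1}|=\alpha_{B_0}<\alpha_{B_i}<\eta$, there is a non-empty open set
of such choices within $\eta$ of $b^0_{j(B_i)}$. The interval $K_{i-1}$ is then
carried, without being cut, onto an interval $K_i$ whose closure lies in the
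interior of $G_{B_i}$. Finally, $K_{m-1}$ is carried into $K_0$. So the forward
orbit $Y$ of $K_0$ is a finite union of intervals. By $(**)$ and our choices,
the only discontinuity in $\overline Y$ is $b_{j(B_0)}$.

Different cycles involve different lines $j(B)$, so we can do this for all
cycles. Avoiding a countable set at each choice, we also make $(\theta,b)$
generic. The normal form of $F$ then has a generic parameter $\ell\in U$.

\smallskip
\emph{Step 5: the type at small scales.} By $(**)$, the orbit of each signed
discontinuity passes from exit to exit and eventually stays in one of the sets
$\overline Y$. For $j=j(B_0)$, the orbits of both $b_j^+$ and $b_j^-$ end in the
set $\overline Y$ of the cycle of $B_0$.

At time $n_e$, the orbit of the signed discontinuity $e$ is within $\tau$ of
the discontinuity on the line $t'(e)$. By genericity, this orbit never hits a
discontinuity at a positive time. Hence $n_e\to\infty$ as $\tau\to0$. For small
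$\tau$, the line $t'(e)$ is therefore the line $j(B_0)$ of the set
$\overline Y$ in which the orbit ends. Thus $t'$ is terminal.

Choose such a $\tau$ outside the group generated by the coordinates of $\ell$.
Then no endpoint of $F^m(D_e)$ with $1\le m\le n_e$ is a discontinuity, so
$(t,\ell)$ is $(\eps,\tau)$-regular for some $\eps>0$. Lemma \ref{lem:pert}
provides the neighbourhood $U'$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:decay}}\label{sub:decay}

Put $\Phi(\tau):=\mu(N_\tau)$. Let $\Psi(\eps,\tau)$ be the $\mu$-measure of
the set of $\ell\in N_\tau$ that are not $(\eps,\tau)$-regular.

\begin{lemma}\label{lem:ineq}
There is $C_0=C_0(d)$, and for each $0<\eps\le\frac18$ there are
$c,\kappa\in(0,1)$ depending only on $\eps$ and $d$, such that
\begin{align}
\Psi(\eps,\tau)&\le C_0\sqrt\eps &&\text{for }\tau\le1,\label{eq:a}\\
\Psi(\eps,\tau)&\le C_0\sqrt\eps\,\Phi(\tau\eps^{-5})
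 +\Psi(\eps^2,\tau\eps^{-5}) &&\text{for }\tau>0,\label{eq:b}\\
\Phi(\kappa\tau)&\le(1-c)\Phi(\tau)+c\,\Psi(\eps,\tau)
 &&\text{for }\tau>0.\label{eq:c}
\end{align}
\end{lemma}

\begin{proof}
The density of $\mu$ varies by a bounded factor on each unit cube, so
\eqref{eq:a} follows from Proposition \ref{prop:nondiv}.

Given $(\eps,\tau)$, tile $\R^E$ by the standard grid of half-open cubes of
side $\eps^2\tau/8$. For each $(\eps,\tau)$-regular $\ell\in N_\tau$, let $Q$
be the cube containing $\ell'=A\ell$, and call $A^{-1}Q$ an
\emph{$(\eps,\tau)$-block}. By Lemma \ref{lem:pert}, all parameters in a block
are $(\eps/2,\tau)$-regular and have the same cut words. In particular
$Q\subset(0,\tau)^E$. The cut words determine $A$ and $t'$, so:
\begin{itemize}
\item two blocks are either equal or disjoint;
\item the blocks cover the regular part of $N_\tau$, and lie in $N_\tau$ up to
a null set.
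\end{itemize}
By the first claim of Lemma \ref{lem:pert}, the density of $\mu$ varies by a
bounded factor on each block. As $A$ is linear, the relative $\mu$-measure of a
subset of a block is comparable to the relative Lebesgue measure of its image
in $Q$.

To prove \eqref{eq:b}, put $\eps_1:=\eps^2$ and $\tau_1:=\tau\eps^{-5}$, and
consider an $(\eps_1,\tau_1)$-block. Its cube has side $\tau/(8\eps)\ge\tau$,
and $\eps\tau\le\eps_1\tau_1/2$. By Lemma \ref{lem:basic}(b), a parameter in
the block is $(\eps,\tau)$-regular whenever its image under $\Ren_{\tau_1}$ is.
By Proposition \ref{prop:nondiv}, this fails on a subset of the block of
relative measure at most $C\sqrt\eps$. The blocks have total measure at most
$\Phi(\tau_1)$. The part of $N_\tau\subset N_{\tau_1}$ outside the blocks has
measure at most $\Psi(\eps_1,\tau_1)$. This gives \eqref{eq:b}.

To prove \eqref{eq:c}, consider the $(\eps,\tau)$-blocks. The pairs
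$(t',\tau^{-1}Q)$ belong to a finite list that depends only on $\eps$ and $d$.
Apply Proposition \ref{prop:dense} to the interior of each cube in the list,
and let $\kappa<1$ be smaller than all the scales obtained. By
Lemma \ref{lem:basic}, there is $c=c(\eps,d)\in(0,1)$ such that a proportion at
least $c$ of every block lies outside $N_{\kappa\tau}$. The blocks have total
measure at least $\Phi(\tau)-\Psi(\eps,\tau)$. Hence
$\Phi(\kappa\tau)\le\Phi(\tau)-c\,(\Phi(\tau)-\Psi(\eps,\tau))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:decay}]
Write $\eps_i:=\eps^{2^i}$, and fix $\eps\le\frac18$ so small that
$C_0\sum_{i\ge0}\eps_i^{1/4}\le\frac12$. Take $c$ and $\kappa$ from
Lemma \ref{lem:ineq}. Choose $\delta_0\in(0,\frac1{40}]$ with
$\kappa^{\delta_0}\ge1-c/2$, and put $C_1:=\kappa^{-\delta_0}$. We claim that
\begin{equation}\label{eq:claim}
\Phi(\tau)\le C_1\tau^{\delta_0}\qquad\text{for all }\tau>0 .
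\end{equation}
This is trivial for $\tau\ge\kappa$. By induction, it suffices to show that if
$\tau\le1$ and \eqref{eq:claim} holds at all scales at least $\tau$, then it
holds at the scale $\kappa\tau$.

Put $\tau_0:=\tau$ and $\tau_{i+1}:=\tau_i\eps_i^{-5}$, so that
$\tau_{i+1}\le\tau\eps_i^{-10}$. Let $m$ be the first index with
$\tau_{m+1}>1$. Apply \eqref{eq:b} to $(\eps_i,\tau_i)$ for $i<m$, and
\eqref{eq:a} to $(\eps_m,\tau_m)$. Using the hypothesis and the inequality
$C_1\tau_{m+1}^{\delta_0}\ge1$, we obtain
\[
\Psi(\eps,\tau)\le C_0\sum_{i=0}^m\eps_i^{1/2}\,C_1\tau_{i+1}^{\delta_0}
\le C_0C_1\tau^{\delta_0}\sum_{i=0}^m\eps_i^{1/2-10\delta_0}
\le\tfrac12C_1\tau^{\delta_0}.
\]
Now \eqref{eq:c} gives
$\Phi(\kappa\tau)\le(1-c/2)\,C_1\tau^{\delta_0}\le C_1(\kappa\tau)^{\delta_0}$.
\end{proof}

\subsection{Proof of the Main Theorem}

\begin{proof}
Let $t$ and $\ell(T)$ be as in Lemma \ref{lem:normal}, so that $d=2r$. For
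$0<\tau<1$, let $Z$ be the set of $\ell\in(0,2]^E$ that are not generic, or lie
in $N_\tau$, or are not $(\tau,\tau)$-regular. By Theorem \ref{thm:decay} and
Proposition \ref{prop:nondiv}, $|Z|\le C\tau^{\delta_0}$.

Let $n\ge C_2\tau^{-2d-1}$, where $C_2=C_2(d)$ is large. Suppose that
$\ell=c\,\ell(T)\notin Z$ for some $c\in[1,2]$. Let $\tilde T\in\ITM(r)$ be
within $1/n$ of $T$, and put $\tilde\ell:=c\,\ell(\tilde T)$. By
\eqref{eq:norm},
\[
|A\tilde\ell-A\ell|\le C\tau^{2-2d}/n\le\tau^3/8 .
\]
By Lemma \ref{lem:pert}, the pair $(t,\tilde\ell)$ is $(\tau/2,\tau)$-regular
and its renormalization has terminal type. By Lemma \ref{lem:stab}, the map
$\tilde T$ satisfies $X_{n+1}=X_n$. Thus $T\notin\mathcal B_n$.

It follows that $(c,T)\mapsto c\,\ell(T)$ sends $[1,2]\times\mathcal B_n$ into
$Z$. This map is injective and its Jacobian is bounded away from zero. Hence
$\operatorname{Leb}(\mathcal B_n)\le C\tau^{\delta_0}$. For $n>C_2$, take
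$\tau=(C_2/n)^{1/(2d+1)}$. After enlarging $C$ to cover the remaining $n$, we
get
\[
\operatorname{Leb}(\mathcal B_n)\le Cn^{-\delta},\qquad
\delta:=\frac{\delta_0}{4r+1}.
\]

Every map of infinite type lies in all the sets $\mathcal B_n$, which proves
the conjecture. Finally, consider a $2/n$-separated set of infinite type maps.
The open balls of radius $1/n$ about its points are disjoint. Since $\ITM(r)$
is a bounded convex set with non-empty interior, a fixed proportion of each
ball lies in $\ITM(r)$, and hence in $\mathcal B_n$. So the set has at most
$Cn^{2r-1-\delta}$ points. This bounds the upper box dimension, which does not
change on passing to the closure.
\end{proof}

\begin{remark}\label{rem:sharp}
The exponent $\delta$ cannot exceed $1$. Consider the maps with
$\frac13<\beta_1<\frac12$, with $T(I_i)\subset[\frac14,1)$ for $i\ge2$, and with
$0<\gamma_1<1/(4n+4)$. They form a set of measure at least a constant times
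$1/n$. For each of them, $\min X_k=k\gamma_1$ for $k\le n+1$, so
$X_{n+1}\ne X_n$.
\end{remark}

\end{document}
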